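\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A quadratic genus bound for surfaces in $\CP\#\CP$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smoothly embedded surface in $\CP\#\CP$ whose homology class is primitive of square $p$ has genus at least $(p-10)/4$. Together with Rokhlin's inequality for divisible classes, this shows that the minimal genus function of $\CP\#\CP$ grows quadratically. As an application, we find topologically slice knots with arbitrarily large smooth genus in $\CP\#\CP$.
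\end{abstract}

\maketitle

\section{Introduction}

Every second homology class $\xi$ of a closed oriented smooth 4-manifold $X$ is represented by a smoothly embedded connected oriented surface. The minimal genus problem asks for the least genus $g_X(\xi)$ of such a surface; see \cite{La} for a survey. Similarly, for a knot $K\subset S^3$, let $g_X(K)$ be the least genus of a smooth oriented surface bounded by $K$ in the punctured manifold $X\setminus \mathring B^4$.

Kronheimer and Mrowka \cite{KM} solved the minimal genus problem for $\CP$, and Ruberman \cite{Ru1} solved it for $S^2\times S^2$ and $\CP\#\overline{\CP}$. Up to orientation, the remaining standard simply connected manifold with $b_2=2$ is $\CP\#\CP$. Its Seiberg--Witten invariants vanish, and even the following coarse questions have been open.

\begin{question}\label{Q}
Let $X=\CP\#\CP$.\\
(1) Does $g_X(\xi)$ tend to infinity with $\xi^2$? If so, at what rate?\\
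(2) Is $g_X(K)$ unbounded as $K$ varies?
\end{question}

Connected sums of plane curves give $g_X(\xi)\leq \xi^2/2$, and better constructions are given in \cite{AN,MMRS}. If $\xi$ is divisible, branched covers give lower bounds \cite{Ro,HS,Br}. If $\xi$ is characteristic, one can use the constraints on spin 4-manifolds \cite{Ya}. There are also adjunction inequalities for configurations of several surfaces \cite{St,Ko}. To our knowledge, no unbounded lower bound was known for primitive classes that are not characteristic. Such a bound must use the smooth structure, since every primitive class is represented by a locally flat torus \cite{LW}.

By a \emph{homology $\CP\#\CP$} we mean a closed connected oriented smooth 4-manifold with $H_1=0$ and positive-definite intersection form of rank two. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be a homology $\CP\#\CP$. Then every primitive class $\xi\in H_2(X;\Z)$ satisfies
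$$g_X(\xi)\geq \frac{\xi^2-10}{4}.$$
\end{theorem}

The coefficient $\frac14$ is the one in Rokhlin's inequality for even classes. The next two theorems answer Question~\ref{Q}.

\begin{theorem}\label{growth}
Every class $\xi\in H_2(\CP\#\CP;\Z)$ satisfies
$$\frac29\,\xi^2-\frac52\leq g_{\CP\#\CP}(\xi)\leq \frac12\,\xi^2 .$$
\end{theorem}

\begin{theorem}\label{knots}
For every $h$ there is a topologically slice knot $K$ such that $g_X(K)>h$ whenever $X$ is a homology $\CP\#\CP$.
\end{theorem}

For $\CP$, the analogue of Theorem~\ref{knots} is due to Marengon, Miller, Ray and Stipsicz \cite{MMRS}. There every class of large square is divisible. In contrast to Theorem~\ref{knots}, every knot bounds a locally flat disk in the punctured $\CP\#\CP$ \cite{KPRT}.

To prove Theorem~\ref{main}, we replace a neighborhood of a genus $g$ surface by a circle fibration over a handlebody, with $\xi^2$ collapsed fibers. The new manifold has $b^+=g+1$. Moving the collapsed fibers around the handles gives families whose Seiberg--Witten invariants are nonzero by wall crossing, in the spirit of \cite{Ru2,LL}. We constrain the extremal classes of these families using the $SU(2)\times U(1)$ monopole equations with two spinors and their circle action. Such equations were used by He, Li and Wang \cite{HLW} to prove the simple type conjecture. The idea of localizing on non-abelian monopoles goes back to \cite{PT,FL}. We need a relation for families that depends on a chamber, so we give the argument in full.

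Our method leaves the following open.

\begin{question}
Is $g_{\CP\#\CP}(\xi)$ asymptotic to $\xi^2/2$? Does the minimal genus function of $\#_n\CP$ grow quadratically for $n\geq3$?
\end{question}

\section{Preliminaries}

We first state two genus bounds. They are needed only for Theorems~\ref{growth} and~\ref{knots}.

\begin{theorem}[\cite{Ro,Vi,Gi}]\label{sig}
Let $X$ be closed with $H_1(X;\Z)=0$. Suppose a knot with vanishing Levine--Tristram signatures bounds a surface of genus $h$ in $X\setminus\mathring B^4$, whose class $\xi$ is divisible by a prime $q$. Put $a=\lfloor q/2\rfloor$. Then
$$2h+b_2(X)\geq \Big|\frac{2a(q-a)}{q^2}\,\xi^2-\sigma(X)\Big|.$$
\end{theorem}

The second bound follows from the case $t=1$ of Zemke's inequality for $\Upsilon_K(t)$.

\begin{theorem}[{\cite[Theorem 1.1]{Ze}}]\label{ups}
Suppose $K$ bounds a surface of genus $h$ and class $\xi$ in a punctured negative-definite 4-manifold with $b_1=0$. Then $-\Upsilon_K(1)\leq h+|\xi^2|/4$.
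\end{theorem}

We identify $H_2$ with $H^2$, and line bundles with their first Chern classes. When $H_1(M;\Z)=0$, we identify a Spin$^c$ structure on $M$ with its characteristic class $c$. Its Dirac operator has complex index $k(c)=(c^2-\sigma(M))/8$. For a Spin$^c$ connection $a$, let $F_a$ be half the curvature of the determinant line. The Seiberg--Witten equations are
\begin{equation}\label{SW}
D_a\phi=0,\qquad \rho(F_a^+)=q(\phi)+\zeta .
\end{equation}
Here $\rho$ is Clifford multiplication, $q(\phi)$ is the trace-free part of $\phi\phi^*$, and $\zeta$ is a section of $i\mathfrak{su}(S^+)$.

Let $E$ be a Hermitian plane and $\Phi\in S^+\otimes E$. Let $\mu(\Phi)$ be the component of $\Phi\Phi^*$ in $i\mathfrak{su}(S^+)\otimes i\mathfrak{su}(E)$, and let $\nu(\Phi)$ be the trace-free part of $\operatorname{tr}_E\Phi\Phi^*$.

\begin{lemma}\label{alg}
There is a constant $C$ such that $|\Psi|^2\leq C|\mu(\Psi)|$ and
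$$|\Phi|^2+|\Psi|^2\leq C\big(|\mu(\Phi)+\mu(\Psi)|+|\nu(\Psi)|\big).$$
\end{lemma}

\begin{proof}
In suitable unitary bases, $\Psi=\alpha\, e_1\otimes f_1+\beta\, e_2\otimes f_2$ with $\alpha,\beta\geq0$. In terms of the Pauli matrices,
$$4\mu(\Psi)=2\alpha\beta(\sigma_1\otimes\sigma_1-\sigma_2\otimes\sigma_2)+(\alpha^2+\beta^2)\sigma_3\otimes\sigma_3$$
and $2\nu(\Psi)=(\alpha^2-\beta^2)\sigma_3$. This gives the first inequality. As a $3\times3$ matrix, $\mu(\Psi)$ has non-positive determinant, which is zero only if $\alpha\beta=0$. The same holds for $\Phi$. So $\mu(\Phi)=-\mu(\Psi)$ forces $\alpha\beta=0$. If also $\nu(\Psi)=0$, then $\Psi=0$, and hence $\Phi=0$. The second inequality follows by homogeneity.
\end{proof}

We will remove zero sets with the following consequence of Serre's finiteness theorem.

\begin{lemma}\label{serre}
Let $N$ be a compact oriented manifold and let $m>0$ be even. Let $y:(N,\partial N)\to(\R^m,\R^m\setminus0)$ be a smooth map with regular value $0$. Suppose $[y^{-1}(0)]=0$ in $H_*(N;\Q)$. Then there is a smooth map $\gamma:\R^m\to\R^m$, with $\gamma^{-1}(0)=\{0\}$ and positive local degree, such that $\gamma\circ y|_{\partial N}$ extends to a nowhere zero map on $N$.
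\end{lemma}

\begin{proof}
By Lefschetz duality, the pullback of the generator of $H^{m-1}(S^{m-1};\Q)$ under $y/|y|:\partial N\to S^{m-1}$ extends over $N$. Since $m-1$ is odd, the telescope of self-maps of $S^{m-1}$ of degrees $1,2,3,\dots$ is a $K(\Q,m-1)$. So $y/|y|$ extends to a map from $N$ to the telescope, and its image lies in a finite stage. Let $\gamma$ be the corresponding self-map of the sphere, multiplied by a radial function that is flat at $0$.
\end{proof}

\section{Families of 4-manifolds associated with a surface}\label{sec:fam}

In this section and the next, $X$ is a homology $\CP\#\CP$, and $\Sigma\subset X$ is a connected surface of genus $g$ in a primitive class $\xi$. We put $p=\xi^2$ and assume, for a contradiction, that
$$p\geq 4g+11.$$

\subsection{The construction}

Let $W$ be the exterior of $\Sigma$. Let $G$ be a handlebody with $\partial G=\Sigma$, and mark $p$ interior points, labeled $1,\dots,p$. Extend the circle bundle $\partial W\to\Sigma$ over the complement of the marked points, so that it is a Hopf bundle around each of them. Adding one point over each marked point gives a smooth 4-manifold $Z$. Put $M=W\cup Z$.

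Equivalently, blow up $p$ points of $\Sigma$ to get a surface of square zero in the class $\hat\xi=\xi-\sum E_j$, and replace its neighborhood $\Sigma\times D^2$ by $G\times S^1$. An arc in $G$ joining the points $j$ and $l$ is covered by a sphere of square $-2$, corresponding to $E_j-E_l$.

Choose disjoint curves in a collar of $\partial G$, parallel to $\partial G$, that form a basis of $H_1(G)$. They are covered by tori $T_1,\dots,T_g$. Let $\TT\subset H_2(M)$ be their span.

\begin{lemma}
We have $H_1(M)=0$, $b^+(M)=g+1$ and $\sigma(M)=2-p$. The sublattice $\TT$ is primitive and isotropic of rank $g$. The lattice $\Lambda=\TT^\perp/\TT$ is identified with $\hat\xi^\perp/\hat\xi$, and has signature $(1,p-1)$.
\end{lemma}

\begin{proof}
Let $M_0$ be the exterior of the blown-up surface. Since $E_1\cdot\hat\xi=1$, we have $H_1(M_0)=0$, and hence $H_1(M)=0$. Additivity gives $\sigma(M)=2-p$ and $\chi(M)=2+p+2g$. The map $H_2(M)\to H_2(M,M_0)=\Z^g$ is onto, and it is given by intersection with the $T_i$. So $\TT$ is primitive, and $\TT^\perp$ is the image of $H_2(M_0)$. Finally, $H_2(M_0)$ is an extension of $\hat\xi^\perp$ by the rim tori, and gluing in $G\times S^1$ kills $\hat\xi$ and half of the rim tori.
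\end{proof}

Let $H\in H_2(W)$ be a lift of a generator of $\xi^\perp\subset H_2(X)$. Then $H^2>0$. For $w\in\TT^\perp$, the \emph{coordinates} $w_j=w\cdot E_j$ are defined up to adding a common constant. Since $\xi$ is primitive, every vector in $\Z^p$ occurs. For the same reason, $H^\perp\subset\Lambda$ consists of the classes $-\sum w_jE_j$ with $\sum w_j=0$.

If $c\in\TT^\perp$ is characteristic, we write $c\cdot(E_j-E_l)=2(\eps_j-\eps_l)$. We call the integers $\eps_j$ the \emph{charges} of $c$. They too are defined up to a constant. If $\bar\eps$ is their mean, then
\begin{equation}\label{square}
c^2=\frac{(c\cdot H)^2}{H^2}-4\sum_j(\eps_j-\bar\eps)^2\geq-4\sum_j\eps_j^2 .
\end{equation}

Now we move the marked points. Fix disjoint solid tori $V_i=\R/\Z\times D^2$ in $G$, parallel to the chosen curves and just outside the collar. A \emph{motion} over $B=(\R/\Z)^r$ consists of homomorphisms $n_j:B\to\R/\Z$, and an index $i(j)$ whenever $n_j\neq0$, such that
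\begin{equation}\label{balance}
\sum_{i(j)=i}n_j=0\quad\text{for each } i.
\end{equation}
At $b\in B$, the point $j$ lies at $(n_j(b),o_j)\in V_{i(j)}$, where the $o_j\in D^2$ are distinct. The points with $n_j=0$ are \emph{stationary}, and they may be placed anywhere off these circles. All our motions have stationary points.

A motion defines a bundle over $B$ with fiber $M$, which is a product over $W$ and the collar. Indeed, the obstruction to extending the circle bundle lies in
$$H^3(B\times G,B\times\partial G)=\Z\oplus \big(H^1(B)\otimes H_1(G)\big),$$
and it vanishes by (\ref{balance}). The extensions form a torsor under $H^2(B\times G,B\times\partial G)=H_1(G)$. Dragging a stationary point around a loop translates this torsor. So the family depends only on the $n_j$ and $i(j)$, up to isomorphisms that induce the identity on $\TT$ and $\Lambda$.

A loop $a\in\Z^r=\pi_1(B)$ acts on $w\in\TT^\perp$ by
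\begin{equation}\label{monodromy}
w\mapsto w\pm\sum_j n_j(a)\,w_j\,T_{i(j)} ,
\end{equation}
where $n_j(a)$ denotes the degree. This is clear for classes from $W$, for the $T_i$, and for spheres over arcs, and these span $\TT^\perp$ rationally.

Two points in $V_i$ can be exchanged, together with their circles, by a half twist of the factor $D^2$. Two stationary points can be exchanged by a half twist in a ball. Such an \emph{exchange} lifts to an isomorphism of families which is the identity on $W$. Over $b=0$, it acts on homology by reflection in the $(-2)$-sphere joining the two points.

A \emph{frame} of rank $r$ is a motion in which the $a$-th coordinate moves just two points, $j_a$ forward and $l_a$ backward at unit speed, and these $2r$ points are distinct. We call $(j_a,l_a)$ the \emph{directions} of the frame. The two circles of each direction lie in a thin solid torus of their own. So the family of a frame is the quotient of $\R^r\times M$ by commuting diffeomorphisms with disjoint supports.

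\subsection{Seiberg--Witten invariants}

Fix a motion over $B=(\R/\Z)^r$ and a fiberwise metric. For each $b$ there is a unique self-dual harmonic form $\omega_b$ of norm one with $[\omega_b]\cdot\TT=0$ and $[\omega_b]\cdot H>0$. Together with the self-dual parts $T_i^+$, it trivializes the bundle of self-dual harmonic forms. This orients the moduli spaces below. Let $\eta_b$ be the multiple of $\rho(i\omega_b)$ with $\|\eta_b\|_{L^2}=1$ for which
$$\int\langle\rho(F_a^+),\eta_b\rangle=-\kappa\, c\cdot[\omega_b],$$
where $\kappa>0$ is a universal constant.

Let $c\in\TT^\perp$ be characteristic, and let $B_c$ be the quotient of $\R^r$ by the stabilizer of $c$ in $\Z^r$. Consider (\ref{SW}) over $B_c$, with uniformly bounded perturbations $\zeta_b$. The usual estimates bound the harmonic norm of $c$ at any solution. This norm is a proper function on $B_c$, so the moduli space $\cM(c)$ is compact. At a solution,
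$$\int\langle q(\phi),\eta_b\rangle=-\kappa\, c\cdot[\omega_b]-\int\langle\zeta_b,\eta_b\rangle .$$
We say that $\zeta$ lies in the \emph{positive chamber} if the right side is positive for all $b$. This condition is convex and excludes reducibles. It can be met because $c\cdot[\omega_b]$ is periodic by (\ref{monodromy}). The negative chamber is defined in the same way, and conjugation identifies it with the positive chamber for $-c$.

We use the positive chamber. The irreducible configurations modulo gauge form a bundle over $B_c$ whose fiber is homotopy equivalent to $\mathbb{CP}^\infty$. A base point in $W$ gives the usual class $x$ of degree two. If $2d=2k(c)-2-g+s$ for an integer $d\geq0$, let
$$\theta^s(c)\in H^s_c(B_c;\Q)$$
be the compactly supported class Poincar\'e dual to the image of $x^d\cap[\cM(c)]$. Otherwise put $\theta^s(c)=0$. These classes determine $[\cM(c)]$ rationally. Define
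$$SW(c,B)=\int_{B_c}\theta^r(c).$$

\begin{lemma}\label{restrict}
(1) The class $\theta^s(c)$ is determined by the numbers $SW(c,B')$, where $B'$ runs over the coordinate subtori of dimension $s$. It is zero if they all vanish.\\
(2) Suppose three subtori satisfy $[B_1]+[B_2]=[B_3]$ in $H_s(B)$. If two of the numbers $SW(c,B_i)$ vanish, then so does the third.
\end{lemma}

\begin{proof}
Let $B'$ be a subtorus of dimension $s$. The components of its preimage in $B_c$ are translates of $B'_c$, so $\theta^s(c)$ has integral $SW(c,B')$ over each. If there are infinitely many components, this integral is zero, because the support is compact. Thus the push-forward of $\theta^s(c)$ to $B$ evaluates on $B'$ to a positive multiple of $SW(c,B')$. This proves (2). It also proves (1), since $H_*(B_c;\Q)\to H_*(B;\Q)$ is injective.
\end{proof}

\begin{lemma}\label{equal}
If a frame $F$ has a direction $(j,l)$ with $\eps_j=\eps_l$, then $SW(c,F)=0$.
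\end{lemma}

\begin{proof}
The exchange of $j$ and $l$ is an automorphism of the family. It fixes $c$, $x$ and the homology orientation, and it reverses one coordinate of the base. So $SW(c,F)=-SW(c,F)$.
\end{proof}

Fintushel and Stern \cite{FS} proved that if an embedded sphere $e$ satisfies $c\cdot e\geq-e^2>0$, and the moduli space of $c$ has non-negative dimension, then $c$ and $c+2e$ have equal invariants. See \cite[Theorem 1.3, Remark 1.5]{OS} for chambers and \cite{Liu} for families. We use this relation in the following form.

\begin{lemma}\label{sphere}
Suppose the points $j$ and $l$ are both stationary, or move in the same solid torus with $n_j=n_l$. If $SW(c,B)\neq0$ and $\eps_j-\eps_l\geq2$, then there is a class $c'$ with $SW(c',B)\neq0$, $c'\cdot H=c\cdot H$ and $c'^2>c^2$.
\end{lemma}

\begin{proof}
An arc carried along with the two points gives a sphere $e$ of square $-2$ in every fiber, with $c\cdot e\geq4$. Put $c'=c+2e$. Then $B_{c'}=B_c$, $c'\cdot H=c\cdot H$ and $c'^2>c^2$. A point traveling beside the arc can be pushed to $\partial G$ without meeting a marked point, and its position factors through a circle. So the family is a product $B\times U$ near $e$, and a base point in $U$ defines the same class $x$.

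Give $U$ a fixed metric of positive scalar curvature, and stretch the neck along $\partial U=\mathbb{RP}^3$. The forms $\eta_b$ converge, uniformly in $b$, to $L^2$ harmonic forms on the complement of $U$. Take for $\zeta_b$ a large negative multiple of a cutoff of this limit, plus a small generic term with compact support. For all long necks, $\zeta$ lies in the positive chamber for both $c$ and $c'$, and the solutions lie over a fixed compact subset of $B_c$.

The gluing argument of \cite{FS} now applies with $b$ as a parameter. On $U$ the only solution is reducible, and its Dirac operator has no kernel. Let $m$ and $m'$ be the dimensions of its cokernel for $c$ and $c'$. The two Spin$^c$ structures agree outside $U$, where they have a common compact parametrized moduli space $\cM_0$. Then $[\cM(c)]=\pm x^m\cap[\cM_0]$ and $[\cM(c')]=\pm x^{m'}\cap[\cM_0]$, with $m-m'=k(c')-k(c)$. Hence $SW(c',B)=\pm SW(c,B)$.
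\end{proof}

A \emph{basic pair} $(c,F)$ consists of a frame $F$ and a characteristic class $c\in\TT^\perp$ with $SW(c,F)\neq0$.

\begin{lemma}\label{exist}
There is a basic pair of rank $g$. For each $C$, the classes $c$ of basic pairs with $c\cdot H\leq C$ have finite image in $\Lambda$.
\end{lemma}

\begin{proof}
Take one direction $(j_i,l_i)$ in each $V_i$. Choose $c$ with $\eps_{j_i}-\eps_{l_i}=1$ for all $i$, and add a multiple of $2H$ to get $k(c)\geq1$. Then $B_c=\R^g$. Write $c^+_b=u_0(b)\omega_b+\sum u_i(b)T_i^+$. By (\ref{monodromy}), the map $(u_1,\dots,u_g)$ is at bounded distance from $\pm2\,\mathrm{id}$, so it has degree $\pm1$. As $\zeta=s\eta$ passes from one chamber to the other, the signed count of reducibles is therefore $\pm1$. By the wall-crossing formula \cite{LL}, each reducible contributes its sign times $\langle x^{k(c)-1},[\mathbb{CP}^{k(c)-1}]\rangle$. So the invariants in the two chambers differ by $\pm1$, and one of $(\pm c,F)$ is basic.

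There are finitely many frames, so for the second statement we may fix one. If $(c,F)$ is basic, then $c^2$ is bounded below because $d\geq0$. If $c\cdot[\omega_b]<0$ for all $b$, then $\zeta=0$ lies in the positive chamber, and a solution gives a uniform bound on $|c\cdot[\omega_b]|$ for some $b$. So $\max_b c\cdot[\omega_b]$ is bounded below. The classes $[\omega_b]$ form a compact subset of the positive cone of $\Lambda\otimes\R$. An unbounded sequence of such $c$ with $c\cdot H\leq C$ would thus have a limiting direction in the closed positive cone that pairs non-positively with $H$. This is impossible.
\end{proof}

From now on, let $r\leq g$ be the least rank of a basic pair. Let $m_0$ be the least value of $c\cdot H$ among basic pairs of rank $r$. The next section is devoted to the following proposition.

\begin{proposition}\label{key}
Let $(c,F)$ be a basic pair of rank $r$ with $c\cdot H=m_0$. Suppose that each direction has $\eps_{j_a}-\eps_{l_a}=\pm1$. Suppose also that there are $2r$ distinct stationary points $j'_a,l'_a$ with $\eps_{j'_a}=\eps_{l'_a}=\eps_{l_a}$. Then\\
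(1) $2k(c)=2+g-r$, and\\
(2) no two of the other $p-4r$ points have charges that differ by exactly $1$.
\end{proposition}

\section{Monopoles with two spinors}\label{sec:mono}

\subsection{The equations}

Suppose Proposition~\ref{key} fails. Write $2d=2k(c)-2-g+r\geq0$ and $s_a=\eps_{j_a}-\eps_{l_a}$. If (2) fails, choose two points with $\eps_{j_0}-\eps_{j'_0}=1$ among the other $p-4r$, and put $\iota=1$. Otherwise put $\iota=0$ and ignore $j_0,j'_0$ below. Then
$$P:=4d+\iota\geq1.$$

Let $F_1=F$, and let $F_2$ be the frame with directions $(j'_a,l'_a)$ in the same solid tori. Together they form a frame over $B=(\R/\Z)^{2r}$. Exchanging each primed point with its unprimed partner turns $(c_1,F_1)=(c,F)$ into a basic pair $(c_2,F_2)$.

Let $\TT'$ be spanned by those $T_i$ whose $V_i$ contains a direction of $F$. By (\ref{monodromy}) and compactness, the set of $t\in\TT$ with $SW(c_i+2t,F_i)\neq0$ is a finite union of cosets of $\TT'$. Order $\TT/\TT'$ lexicographically, and translate $c_1$ and $c_2$ so that
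\begin{equation}\label{lex}
0\text{ is the largest of these cosets, for } i=1,2.
\end{equation}

Put $v=(c_2-c_1)/2$, so that $v\cdot H=0$. Choose $L_0\in\TT^\perp$ with the coordinates below, and put $L=L_0+\lambda H$ for a large integer $\lambda$. All coordinates not shown are zero.
$$
\begin{array}{c|cccccc}
 & j_a & l_a & j'_a & l'_a & j_0 & j'_0\\ \hline
v & -s_a & 0 & s_a & 0 & -1 & 1\\
L & -s_a & s_a & 0 & 0 & -1 & 0
\end{array}
$$
Then $v\cdot L=-r-\iota$. The class $c_1+L$ has equal coordinates at the two points of each direction, so the monodromy fixes it.

Let $c_0\in\TT^\perp$ be a characteristic class with zero charges, and let $S^\pm$ be its spinor bundles. Let $E=L_1\oplus L_2$, where $c_0+2L_1=c_1$ and $L_2=L_1+L$. Both $c_0$ and $\det E=c_1+L-c_0$ are invariant. They extend over the family, since it has a product part and $H^1(M)=0$. Put $Q=v-L$, and let $B_Q$ be the quotient of $\R^{2r}$ by the stabilizer of $Q$.

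Choose the metrics to contain flat necks $[0,R]\times T^3$ around the tori $T_i$. Fix connections on $S^\pm$ and $\det E$ that are flat on the necks. For $\ell\geq0$, let $E_\ell$ be the rank two bundle with the same determinant as $E$ and with $c_2(E_\ell)=c_2(E)-\ell$.

A \emph{configuration of level $\ell$} is a tuple $z=(b,A,A',\Phi,\Psi)$. Here $b\in B_Q$, the connection $A$ on $E_\ell$ induces the fixed one on $\det E$, and $A'$ is a connection on $Q$. The spinors are $\Phi\in\Gamma(S^+\otimes E_\ell)$ and $\Psi\in\Gamma(S^+\otimes E_\ell\otimes Q)$. All fields are of class $W^{1,6}$. We write $\cS(z)=0$ for the equations
\begin{equation}\label{eq}
\begin{aligned}
D_A\Phi&=0, &\qquad \rho(F_A^+)_0&=\mu(\Phi)+\mu(\Psi),\\
D_{A,A'}\Psi&=0, & \rho(F_{A'}^+)&=\nu(\Psi)-\tau\eta_b .
\end{aligned}
\end{equation}
The gauge group consists of the determinant one automorphisms of $E_\ell$ and the automorphisms of $Q$. It acts freely when neither spinor vanishes identically. The quotient $\cB_\ell$ of this set is a Banach manifold fibered over $B_Q$. Its definition does not require $E_\ell$ to extend over the family.

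The circle acts on $\cB_\ell$ by multiplying $\Phi$. We call its fixed points \emph{abelian}. At such a point there is a parallel splitting $E_\ell=L'_1\oplus L'_2$, and $\Phi$ is a section $\phi$ of $S^+\otimes L'_1$. The spinor $\Psi$ is a section $\psi$ either of $S^+\otimes L'_1\otimes Q$ (type $\delta=1$) or of $S^+\otimes L'_2\otimes Q$ (type $\delta=-1$). Let $c'_1,c'_2$ be the Spin$^c$ structures of $\phi,\psi$, and put $L'=L'_2-L'_1=c_1+L-c'_1$. Then
\begin{equation}\label{level}
\ell=\frac{L'^2-L^2}{4},\qquad
c'_2-\delta c'_1=\begin{cases}2Q,&\delta=1,\\ c_1+c_2,&\delta=-1.\end{cases}
\end{equation}
We index the components of the fixed set by $\beta$. The component $\cB_\beta$ is a bundle over the quotient $B_\beta$ of $\R^{2r}$ by the common stabilizer of $c'_1$ and $c'_2$. Its fiber is homotopy equivalent to $\mathbb{CP}^\infty\times\mathbb{CP}^\infty$, with generators $x_1,x_2$.

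\subsection{Abelian solutions}

\begin{lemma}\label{abelian}
Choose $\tau$ large, and then $R$ large.\\
(1) No solution of (\ref{eq}), at any level, has $\Phi=0$ or $\Psi=0$.\\
(2) Every abelian solution has $c'_1,c'_2\in\TT^\perp$.\\
(3) For such classes, the virtual class $[\cM_\beta]\in H_*(\cB_\beta;\Q)$ is, up to sign, that of the fiber product of $\cM(c'_1)$ and $\cM(c'_2)$ over $B_\beta$. The first factor is taken in the chamber of sign $-\delta$, and the second in the positive chamber.
\end{lemma}

\begin{proof}
Norms are $L^2$ norms, and constants are independent of $\tau$, $R$, $b$, $\ell$ and $\beta$. A fixed class in $\TT^\perp$ has a representative supported off the necks, so its pairing with $[\omega_b]$ is bounded. Thus the last equation gives
$$h:=\int\langle\nu(\Psi),\eta_b\rangle=\tau+O(1).$$
Write $\nu(\Psi)=h\eta_b+\nu^\perp$ and $\bar\mu=\mu(\Phi)+\mu(\Psi)$. The fixed curvature terms in the Weitzenb\"ock formula are supported off the necks. So that formula and Lemma~\ref{alg} give
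$$\|\bar\mu\|^2+\|\nu^\perp\|^2\leq h(\tau-h)+C\big(\|\bar\mu\|+\|\nu^\perp\|+h\big).$$
Hence $\|\bar\mu\|^2\leq C\tau$. We have $\Psi\neq0$ because $h>0$. If $\Phi=0$, then Lemma~\ref{alg} gives $h\leq C\|\bar\mu\|$, which is false for large $\tau$. This proves (1).

At an abelian solution, the same estimate bounds the self-dual curvature of $L'$. Since $L'^2\geq L^2$, its full curvature has square norm at most $C\tau$. If $L'\cdot T_i\neq0$, the neck around $T_i$ alone contributes at least $R/C$. This proves (2) for large $R$.

Let $F=(F_{a_1},F_{a_2})$ be the curvatures of the two Spin$^c$ connections, and let $q=(q(\phi),q(\psi))$. The abelian curvature equations read
$$\rho(F^+)=\mathsf G\,(q-h^*\eta_b)+\zeta^0,\qquad
\mathsf G=\frac12\begin{pmatrix}1&\delta\\ \delta&3\end{pmatrix},\quad h^*=\begin{pmatrix}-\delta\tau\\ \tau\end{pmatrix},$$
where $\zeta^0$ is fixed and supported off the necks. Deform $\mathsf G$ linearly to the identity, and then increase $\tau$. The matrix stays positive-definite, so the solution sets stay compact. Put $\tilde q=q-h^*\eta_b$. By (\ref{level}),
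$$\int\langle \mathsf G\tilde q,h^*\eta_b\rangle=-\kappa\tau\,(c'_2-\delta c'_1)\cdot[\omega_b]+O(\tau)=O(\tau).$$
The Weitzenb\"ock formula gives $\int\langle\mathsf G\tilde q,q\rangle\leq C\|q\|$. Hence $\|\tilde q\|^2\leq C\tau$ throughout the deformation, and neither spinor vanishes. At the end we have two uncoupled copies of (\ref{SW}). Once $\tau$ is large enough, depending on $\beta$, they lie in the stated chambers.
\end{proof}

Call $\beta$ \emph{essential} if $[\cM_\beta]\neq0$. Let $\beta_0$ be the component with $\delta=-1$ and $(c'_1,c'_2)=(c_1,c_2)$.

\begin{lemma}\label{essential}
For large $\lambda$, every essential component has type $-1$ and level $0$. Its class is $N_\beta[\mathbb{CP}^{d_1}\times\mathbb{CP}^{d_2}]$, carried by a single fiber. The component $\beta_0$ is essential, with $d_1=d_2=d$. Every other essential component has $d_1+d_2<2d$. The essential pairs $(c'_1,c'_2)$ and the numbers $|N_\beta|$ do not depend on $\lambda$.
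\end{lemma}

\begin{proof}
By Lemma~\ref{abelian}, the images in $B_\beta$ of the classes $x_1^{d_1}x_2^{d_2}\cap[\cM_\beta]$ are dual to products $\pm\theta^{s_1}(-\delta c'_1)\cup\theta^{s_2}(c'_2)$. By Lemma~\ref{restrict} and the minimality of $r$, a nonzero product has $s_1,s_2\geq r$. Since $\dim B_\beta=2r$, it has $s_1=s_2=r$. So the class has the stated form, and both $-\delta c'_1$ and $c'_2$ belong to basic pairs of rank $r$. In particular, both pair with $H$ to at least $m_0$.

If $\delta=1$, then (\ref{level}) gives $2m_0\leq 2Q\cdot H=-2L\cdot H$. This fails for large $\lambda$.

So $\delta=-1$ and $(c'_1,c'_2)=(c_1+2w,c_2-2w)$, where $w\in\TT^\perp$ and $w\cdot H=0$. Normalize the coordinates of $w$ to have sum zero. Then
$$\ell=-\sum_j w_j(w_j-L_j),\qquad d_1+d_2=2d-\sum_jw_j(w_j-v_j),$$
where $L_j$ and $v_j$ are the coordinates in the table. Since $\ell\geq0$ and $|L_j|\leq1$, we get $\ell=0$ and $w_j\in\{0,L_j\}$ for all $j$. If some $w_{l_a}\neq0$, then $d_1+d_2<2d$.

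Suppose all $w_{l_a}$ vanish, but $w\notin\TT$. Since the coordinates sum to zero, $w_{j_a}=-s_a$ for some $a\geq1$. Then $c'_1$ has equal charges on this direction and on all the directions of $F_2$. Any $r$ directions include one of these, so $\theta^r(c'_1)=0$ by Lemmas~\ref{restrict} and~\ref{equal}. Thus $\beta$ is not essential.

Finally, suppose $w\in\TT$. By the same lemmas, $\theta^r(c'_i)$ is pulled back from the family of $F_i$. So $N_\beta=\pm SW(c_1+2w,F_1)\,SW(c_2-2w,F_2)$. By (\ref{lex}), this is nonzero exactly when $w\in\TT'$. By (\ref{monodromy}), these $w$ form a single orbit of the stabilizer of $Q$, and they give the component $\beta_0$.
\end{proof}

The inessential components may contain solutions at positive levels. We now introduce perturbations that remove them.

\subsection{Perturbations and compactness}

The following perturbations are modeled on holonomy perturbations; compare \cite{Kr}. Put $\hat\Phi=\Phi/\sqrt{1+|\Phi|^2}$. Let $f_t$, $0\leq t\leq1$, be an isotopy of $M$ starting at the identity, and let $\alpha$ be a smooth section of $(S^+)^*$. For $o\in M$, transport $\alpha(\hat\Phi)$ from $f_1(o)$ back to $o$ along the track of the isotopy, using $A$. This gives a continuous section of $E_\ell$, which we call a \emph{sample} of $\Phi$. Samples of $\Psi$ are sections of $E_\ell\otimes Q$, defined in the same way.

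Let $\mathcal A$ be the unital algebra over $C^\infty(M;\C)$ generated by the expressions $\varphi\otimes\varphi'^*$, where $\varphi,\varphi'$ are samples of the same spinor. An element of $\mathcal A$ assigns an endomorphism of $E_\ell$ to each configuration of each level. An \emph{admissible perturbation} of (\ref{eq}) is a finite sum of terms of the following kinds:
\begin{itemize}
\item $\chi\otimes a\varphi$ in a Dirac equation, where $\chi\in C^\infty(S^-)$, $a\in\mathcal A$, and $\varphi$ is a sample of the corresponding spinor;
\item $\zeta\otimes(a+a^*)_0$ or $\zeta$ in a curvature equation, where $\zeta\in C^\infty(i\mathfrak{su}(S^+))$.
\end{itemize}
Each term is defined in a local trivialization of the family and multiplied by a cutoff function of $b$. An \emph{admissible function} is a polynomial in $\|\hat\Phi\|^2_{L^2}$, $\|\hat\Psi\|^2_{L^2}$ and integrals $\int\operatorname{Re}\operatorname{tr}a$, with coefficients smooth in $b$. A \emph{weight two function} is a finite sum of integrals $\int\langle a\varphi\wedge a'\varphi',\varsigma\rangle$, cut off in the same way. Here $\varphi,\varphi'$ are samples of $\Phi$, and $\varsigma$ is a smooth section of $\det E$.

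All of these are equivariant for the gauge group and the circle. They are smooth maps of the fields in the $C^0$ topology, so they change the linearized equations by compact operators. Each admissible perturbation is uniformly bounded in $C^0$.

\begin{lemma}\label{rich}
(1) At a non-abelian point of $\cB_\ell$, the admissible perturbations are dense in the $L^6$ target of $\cS$, and some weight two function is nonzero.\\
(2) At an abelian point, they span every fiber of the target bundle of the abelian equations, and are dense in its $L^6$ sections.\\
(3) Admissible functions separate the abelian points of all levels.
\end{lemma}

\begin{proof}
Every smooth path is a track of an isotopy. So the samples of $\Phi$ span the smallest parallel subbundle of $E_\ell$ containing $\Phi$, and likewise for $\Psi$. At a non-abelian point, either one of these subbundles is $E_\ell$, or they are lines that are neither equal nor orthogonal. In both cases $\mathcal A$ evaluates onto each fiber of $\operatorname{End}E_\ell$. At an abelian point it evaluates onto the diagonal endomorphisms. A $C^\infty(M;\R)$-module of continuous sections that spans every fiber is dense. This gives (1) and (2).

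For (3), the admissible functions determine $b$, the type $\delta$, and all pointwise inner products of samples of the same spinor. Suppose they agree at two abelian points. Matching the samples then gives isometries between the line bundles that carry the spinors. These isometries preserve the spinors and commute with parallel transport. So they define a gauge equivalence.
\end{proof}

\begin{lemma}\label{compact}
Let $\pi_n\to\pi$ in a finite-dimensional space of admissible perturbations, and let $\cS(z_n)=\pi_n(z_n)$. Then the levels of the $z_n$ are bounded. There is a subsequence of constant level $\ell$, and a solution $z$ of $\cS(z)=\pi(z)$ of level $\ell'\geq\ell$, such that all admissible functions and weight two functions converge to their values at $z$. If $\ell'=\ell$, the subsequence converges in $W^{1,6}$ modulo gauge. This is always the case if the $z_n$ are abelian.
\end{lemma}

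\begin{proof}
Put $u=|\Phi|^2+|\Psi|^2$, and pair the two Weitzenb\"ock formulas with $u^m\Phi$ and $u^m\Psi$. The perturbations are bounded. So the error term containing $\nabla u$ is absorbed by $\frac m2\int u^{m-1}|\nabla u|^2$, and Lemma~\ref{alg} gives
$$\int u^{m+2}\leq C_m\int(u^{m+1}+u^m).$$
Hence the spinors and the self-dual curvatures are bounded in every $L^q$ with $q<\infty$. By the Chern--Weil formula, the levels and the $L^2$ norms of the curvatures are bounded. In particular $b_n$ stays in a compact subset of $B_Q$, and $A'_n$ is bounded in $W^{1,6}$ in Coulomb gauge.

Pass to a subsequence, and let $Y$ be the finite set where the energy of $A_n$ concentrates. On small balls away from $Y$, use Uhlenbeck's Coulomb gauge \cite{U1}. The elliptic estimates for $d^*+d^+$ and the Dirac operator bound all the fields in $W^{1,6}_{loc}$. After patching as in \cite[Section 4.4]{DK}, a subsequence converges on $M\setminus Y$, locally uniformly and weakly in $W^{1,6}_{loc}$. For a given isotopy, almost every track misses $Y$. So the samples converge almost everywhere and boundedly. Thus the functions in the statement converge, and the limit solves the perturbed equations.

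The limiting connection has finite energy, so it extends over $Y$ as a $W^{1,2}$ connection on a new bundle \cite[Theorem 2.1]{U2}. Its self-dual curvature is in $L^6$, so it is of class $W^{1,6}$ in Coulomb gauge. The spinors lie in every $L^q$. So the Dirac equations hold weakly across $Y$, and the spinors are of class $W^{1,6}$ as well.

The self-dual curvatures converge in $L^2$. Hence the energy lost at $Y$ is a positive multiple of $\ell'-\ell$. If $\ell'=\ell$, then $Y$ is empty, and the elliptic estimates in Coulomb gauge relative to the limit give strong convergence. For abelian solutions, the $L^2$ bound leaves only finitely many splittings, and the linear elliptic estimates apply globally.
\end{proof}

\begin{lemma}\label{kill}
There are an admissible perturbation $\pi_*$, a linear family $\pi_y$ of admissible perturbations with $y\in\R^m$, a radius $R_0$, and an $\R^m$-valued map $f(z,y)$ with the following properties. The map $f$ is a smooth function of $y$ and of finitely many admissible functions. The system
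\begin{equation}\label{system}
\cS(z)=\pi_*(z)+\pi_y(z),\qquad f(z,y)=0,\qquad |y|\leq R_0
\end{equation}
has no solution with $|y|=R_0$, none with a vanishing spinor, and none in an inessential component. On each essential component its virtual class is $N[\cM_\beta]$, for a single integer $N>0$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{rich} and~\ref{compact} and Sard's theorem, a small admissible $\pi_*$ makes the abelian equations regular, without creating solutions with a vanishing spinor. Put $\cS_*=\cS-\pi_*$. Its zero sets $\cM_\beta\subset\cB_\beta$ are closed oriented manifolds, and only finitely many are nonempty.

Step 1. Let $\beta$ be inessential. For a linear family $\pi_y$, let $U_\beta\subset\cB_\beta\times\R^m$ be the oriented manifold of regular abelian solutions of $\cS_*(z)=\pi_y(z)$. We claim that $\cM_\beta\times0$ is rationally null-homologous in $U_\beta$ if the family is large enough.

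Choose a compact set $D\subset\cB_\beta$ in which $\cM_\beta$ is rationally null-homologous. By Lemma~\ref{rich}(2), there are admissible perturbations $\pi^1,\dots,\pi^n$ that span every fiber of the abelian target, for all $z\in D$. Let $\Gamma=L^6(M;\R^n)$, and put
$$\Theta(z,e)=\cS_*(z)-\sum_i e_i\,\pi^i(z),\qquad e\in\Gamma.$$
The pointwise solution of least norm gives a continuous map $e^0:D\to\Gamma$ with $\Theta(z,e^0(z))=0$. It vanishes on $\cM_\beta$.

The derivative of $\Theta$ in $z$ is Fredholm, and its derivative in $e$ is onto. So there is a finite-dimensional space $\Gamma_1$ of smooth functions such that $d\Theta$ is onto on $T\cB_\beta\oplus\Gamma_1$ along the graph of $e^0$. Choose a continuous family of right inverses there. The implicit function theorem with parameters gives an $\epsilon>0$ with the following property. For $z\in D$ and $\|e-e^0(z)\|<\epsilon$, the point $(z,e)$ can be corrected, in the directions of $\cB_\beta$ and $\Gamma_1$, to a nearby regular zero of $\Theta$. The correction is continuous in $(z,e)$, and it is trivial when $e=e^0(z)$.

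By a partition of unity, $e^0$ is within $\epsilon$ of a continuous map $e^1$ that vanishes on $\cM_\beta$ and takes values in a finite-dimensional space $\Gamma_2\supset\Gamma_1$ of smooth functions. The space $\Gamma_2$ parametrizes a linear family of admissible perturbations. Correcting $(z,e^1(z))$ gives a map $D\to U_\beta$ that extends the inclusion of $\cM_\beta\times0$. This proves the claim. It remains true for larger families. So one family, with $m>0$ even, serves for all inessential $\beta$.

Step 2. The projection $y:U_\beta\to\R^m$ has $0$ as a regular value, with preimage $\cM_\beta$. Choose compact codimension zero submanifolds of the $U_\beta$ that contain the $\cM_\beta$ in their interiors and carry the null-homologies. Choose $R_0$ so that $|y|<R_0$ on them. Apply Lemma~\ref{serre} to these manifolds. By going far enough along the telescope, we may use the same $\gamma$ for all of them. Let $N$ be its degree.

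Let $\mathcal K$ be the space of abelian solutions of $\cS_*(z)=\pi_y(z)$, of all levels, with both spinors nonzero and $|y|<R_0$. We have obtained a continuous map $f_0:\mathcal K\to\R^m$ that has no zeros on the inessential components. It equals $\gamma(y)$ on the essential components and outside a compact set.

By Lemma~\ref{compact}, a sequence leaving every compact subset of $\mathcal K$ has a limit point with $|y|=R_0$ or with a vanishing spinor. In both cases $y\neq0$ at the limit. So $|f_0|$ has a positive lower bound on the inessential components. Moreover, the function
$$\varpi=(R_0^2-|y|^2)\,\|\hat\Phi\|^2_{L^2}\,\|\hat\Psi\|^2_{L^2}$$
is positive on $\mathcal K$ and vanishes at infinity. By Lemma~\ref{rich}(3) and the Stone--Weierstrass theorem, we can approximate $f_0-\gamma(y)$ uniformly on $\mathcal K$ by $\varpi f_1$, where $f_1$ is a polynomial in $y$ and admissible functions. Put $f=\gamma(y)+\varpi f_1$. This is defined for all configurations.

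For a close approximation, $f$ has no zeros on the inessential part of $\mathcal K$. Where $|y|=R_0$ or a spinor vanishes, $f=\gamma(y)$, so (\ref{system}) has no solutions there. On an essential component, the homotopy $\gamma(y)+s\varpi f_1$, $0\leq s\leq1$, has compact zero set. At $s=0$ the virtual class is $N[\cM_\beta]$.
\end{proof}

\subsection{Localization}

\begin{proof}[Proof of Proposition~\ref{key}]
At an abelian point of type $-1$, the circle acts nontrivially on three summands of the linearized equations, up to compact terms. They are the two off-diagonal Dirac operators and the operator $d^*+d^+$ twisted by $L'$. Their complex indices are
$$k_+=k(c'_1+2L'),\qquad k_-=k(c'_2-2L'),\qquad n=-L'^2-(g+2).$$
At $\beta_0$ their sum is $2k(c)-2-g-v\cdot L=2d+\iota$, while $\dim\cM_{\beta_0}=4d$. So $\cS$ has real index $2P$ on $\cB_0$. Raising the level by one lowers the instanton index by $8$, and raises the real index of each Dirac operator by $2$. Thus the index on $\cB_\ell$ is $2P-4\ell$.

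Enlarge the target of (\ref{system}) by $\C^{P-1}$, on which the circle acts with weight two. Let the new component of the section be zero. The index at level $\ell$ is now $2-4\ell$.

We first remove all solutions of positive level. Suppose the largest level with a solution is $\ell>0$. By Lemma~\ref{compact}, the solutions of this level form a compact set. By Lemmas~\ref{essential} and~\ref{kill}, none of them is abelian. By Lemma~\ref{rich}(1), finitely many admissible perturbations, constants in $\R^m$ and weight two functions span all the cokernels on this set. The index is negative, so a small generic combination of them leaves no solutions of level $\ell$. By Lemma~\ref{compact}, a small enough perturbation creates no solutions of larger level and preserves the conclusions of Lemma~\ref{kill}. After finitely many steps, all solutions have level zero.

We now have an equivariant Fredholm section of index two over $\cB_0\times\{|y|<R_0\}$, with compact zero set. Its determinant line is orientable. Indeed, the Dirac parts are complex, and the instanton part is oriented by $\det E$ and the homology orientation \cite{Do}, both of which the monodromy preserves.

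Choose finitely many smooth sections that span the cokernels along the zero set. Replacing them by Fej\'er means for the circle action, we may assume they lie in a finite-dimensional representation $O$ of the circle. Solving the equations modulo $O$ gives an oriented finite-dimensional manifold $\mathcal N$ with a circle action. It has an equivariant map to $O$ with compact zero set, and $\dim\mathcal N=\dim O+2$. The integral over $\mathcal N$ of the equivariant Thom class of $O$ has degree $-2$, so it vanishes. The localization formula \cite{AB} gives
\begin{equation}\label{loc}
\sum_{\beta\ \text{essential}}\pm N\Big\langle \frac{t^{P-1}}{e_\beta},[\cM_\beta]\Big\rangle=0 .
\end{equation}
Here $t$ is the Euler class of the weight two representation, and $e_\beta$ is the equivariant Euler class of the index bundle of the three operators above.

By Lemma~\ref{essential}, we need $e_\beta$ only on a fiber of $\cB_\beta\to B_\beta$. In Coulomb gauge the connections form a contractible space. So each of the three index bundles is a multiple of the line bundle associated with a character of the constant symmetries. Let $t/2$, $\alpha$ and $\alpha'$ be the weights of the circle, of the diagonal gauge transformations acting on $L'_2$, and of the gauge transformations of $Q$. Then $\phi$ and $\psi$ have weights $x_1=t/2-\alpha$ and $x_2=\alpha+\alpha'$. The three summands have weights $t/2+\alpha$, $\alpha'-\alpha$ and $2\alpha$. Therefore
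$$e_\beta=\pm(t-x_1)^{k_+}(t-2x_1-x_2)^{k_-}(t-2x_1)^{n}.$$
So (\ref{loc}) says that $\sum\pm N_\beta I_\beta=0$, where $I_\beta$ is the coefficient of $x_1^{d_1}x_2^{d_2}$ in
$$(1-x_1)^{-k_+}(1-2x_1-x_2)^{-k_-}(1-2x_1)^{-n}.$$
This coefficient is a polynomial in $k_+,k_-,n$, whose part of top degree is
$$\frac{(k_++2k_-+2n)^{d_1}\,k_-^{d_2}}{d_1!\,d_2!}.$$
We have $k_\pm=\frac12\lambda^2H^2+O(\lambda)$ and $n=-\lambda^2H^2+O(\lambda)$. So $I_\beta$ is a polynomial in $\lambda$ of degree exactly $2(d_1+d_2)$. By Lemma~\ref{essential}, the term of $\beta_0$ has degree $4d$, and the finitely many other terms have smaller degree. Thus the sum is nonzero for large $\lambda$, whatever the signs are. This is a contradiction.
\end{proof}

\section{Genus bounds}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose $p\geq4g+11$, and keep the notation of Section~\ref{sec:fam}. Among the basic pairs $(c,F)$ of rank $r$ with $c\cdot H=m_0$, choose one with $c^2$ maximal. This is possible by Lemma~\ref{exist}. We keep $c$ fixed and modify $F$. For any frame of rank $r$ that forms a basic pair with $c$, Lemma~\ref{sphere} shows that the charges of the stationary points differ by at most $1$.

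Let $(j,j^*)$ be a direction of $F$, and let $l,j',l'$ be three stationary points of equal charge. Place them in the same solid torus as $j$. The direction $(j,j^*)$ is the sum of $(j,l)$ and $(l,j^*)$. By Lemma~\ref{restrict}(2), we can replace it by one of these and still have a basic pair. After renaming, the new direction is $(j,l)$. By Lemma~\ref{equal}, $\eps_j\neq\eps_l$.

We claim that $\eps_j-\eps_l=\pm1$. Replacing $(j,l)$ by $(j',l')$ gives a vanishing invariant, by Lemma~\ref{equal}. So by Lemma~\ref{restrict}(2), replacing it by $(j,l)+(j',l')$ gives a nonzero invariant. In this motion $j$ and $j'$ travel together. If $|\eps_j-\eps_{j'}|\geq2$, then Lemma~\ref{sphere} gives a class $c'$ with nonzero invariant for this motion, with $c'\cdot H=m_0$ and $c'^2>c^2$. By Lemma~\ref{restrict}(2) again, $c'$ belongs to a basic pair of rank $r$. This contradicts the choice of $c$ and proves the claim.

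Apply this procedure to each direction in turn, and set aside the pair $j',l'$ each time. Call a stationary point \emph{free} if it has not been set aside. There are always at least $p-4r\geq11$ free points, and their charges take at most two values. So three free points of equal charge are always available.

At the end, the hypotheses of Proposition~\ref{key} hold. Hence $2k(c)=2+g-r$, and all free points have the same charge, which we normalize to be $0$.

Suppose $\eps_{l_a}\neq0$ for some $a$. Repeat the procedure on the $a$-th direction with three free points, and release the old points $j'_a,l'_a$. The hypotheses of Proposition~\ref{key} still hold. But the free points now have two different charges, which differ by exactly $1$. This is impossible.

So the points $j_a$ have charge $\pm1$, and all other points have charge $0$. By (\ref{square}),
$$-4r\leq c^2=8k(c)+\sigma(M)=4(2+g-r)+2-p.$$
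Thus $p\leq4g+10$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
The upper bound comes from connected sums of plane curves. For primitive classes, the lower bound follows from Theorem~\ref{main}. For the other classes, apply Theorem~\ref{sig} to the unknot. Since $2a(q-a)/q^2\geq4/9$, it gives $g_{\CP\#\CP}(\xi)\geq\frac29\xi^2-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{knots}]
Let $J_m$ be the connected sum of $m$ copies of the positive untwisted Whitehead double of the right-handed trefoil. It is topologically slice \cite{FQ}, has genus $m$, and satisfies $\Upsilon_{J_m}(1)=-m$ \cite{OSS}. Let $K$ be its mirror image.

Suppose $K$ bounds a surface of genus at most $h$ and class $\xi$ in $X\setminus\mathring B^4$. Reversing the orientation and applying Theorem~\ref{ups} gives $\xi^2\geq4(m-h)$. If $\xi$ is not primitive, Theorem~\ref{sig} gives $\xi^2\leq\frac92(h+2)$. This is impossible when $m$ is large compared with $h$. So $\xi$ is primitive. Cap off the surface with a Seifert surface, and apply Theorem~\ref{main}. We obtain
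$$4(m-h)\leq\xi^2\leq4(m+h)+10.$$
The intersection form of $X$ is diagonal, so $\xi^2$ is a sum of two squares. Such integers have density zero. Hence there are arbitrarily large $m$ for which this interval contains none of them. For these $m$ we have $g_X(K)>h$.
\end{proof}

\end{document}
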